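\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\g}{\gamma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Local maxima of the determinant of the Laplacian in genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Klein quartic is a strict local maximum of the determinant of the hyperbolic Laplacian on the moduli space of genus three. We prove the same for the curve $v^4=u^3+1$, so the determinant has more than one local maximum in this genus. The proof rests on a formula for the full real Hessian at a critical point, valid in every genus, in terms of two classical kernels and two Poincar\'e series of weight four.
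\end{abstract}

\section{Introduction}

We bring together two objects attached to a closed hyperbolic surface: the \emph{determinant of the Laplacian} and the \emph{Poincar\'e series obtained by differentiating Eichler integrals}. The second gives enough control over the first to decide, for explicit surfaces, whether they are local maxima.

The determinant of a closed hyperbolic surface $X$ of genus $g$ is
$$\det \Delta_X=\exp(-\zeta_X'(0)), \qquad \zeta_X(\sigma)=\sum_{\lambda_j>0}\lambda_j^{-\sigma},$$
where the $\lambda_j$ are the eigenvalues of the Laplacian. Osgood, Phillips and Sarnak \cite{OPS} showed that constant curvature maximises the determinant among the metrics of given area in a conformal class, and that the hexagonal torus is the overall maximum in genus one. For $g \ge 2$ the determinant tends to $0$ at the boundary of the moduli space $\mathcal M_g$ \cite{W}, so it attains a maximum. Finding the extremal surfaces, that is, the minima of the \emph{height} $-\log\det\Delta$, is a problem that goes back to \cite{OPS} and is discussed by Sarnak in \cite{Sa}.

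The natural candidates are the surfaces with many automorphisms, which are critical points for reasons of symmetry. In genus two, Strohmaier and Uski \cite{SU} gave numerical evidence that the Bolza surface is the maximum. Klein, Kokotov and Korotkin \cite{KKK} studied the corresponding problem for the Bergman metric, where theta functions give a closed formula. We consider the hyperbolic metric in genus three and answer two questions.

{\it Question 1.} Is the Klein quartic, the most symmetric surface of genus three, a local maximum of the determinant?

The Hermitian part of the Hessian of $\log\det\Delta$ is given by the local index theorem of Zograf and Takhtajan \cite{ZT}; see also \cite{FRZ}. This does not answer the question. The automorphism group of the Klein quartic acts on quadratic differentials through a real representation, so symmetry does not remove the complex bilinear part of the Hessian, and the sizes of the two parts have to be compared. We carry out the comparison and find that the answer is yes (Th.~\ref{main}). To our knowledge, no hyperbolic surface of genus three was previously proved to be a local maximum.

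{\it Question 2.} Does the determinant have only one local maximum on $\mathcal M_3$?

If it did, a local computation would identify the extremal surface. The answer is no: the curve $v^4=u^3+1$ is also a strict local maximum (Th.~\ref{main} and Cor.~\ref{two}). In this respect the determinant behaves like the systole \cite{Sch}.

Our results are local. We do not determine the global maximum on $\mathcal M_3$, and we do not compare the values at the two curves.

Both answers come from the second object. The gradient of $\log\det\Delta$ is the difference of two projective connections \cite{ZT, Fay}. One is defined by the Schiffer kernel and the other by the Fuchsian uniformisation. The variation of the latter is the third derivative of an Eichler integral, and it is represented by two Poincar\'e series of weight four. This description is due to Ahlfors \cite{Ah}, and the same series occur in Takhtajan's treatment of Liouville theory \cite{Ta}. Combined with Rauch's formulas it gives the full Hessian (Th.~\ref{hess}).

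For each of our two curves, symmetry then reduces the problem to one Taylor coefficient. The contribution of the Schiffer kernel can be found exactly. In the Poincar\'e series we sum the nearest terms with their phases and bound all the others by an area argument. The only numerical work is the evaluation of elementary functions and of the gamma function at a few rational points.

\section{The second variation of the determinant}

\subsection{Definitions and notation}

\subsubsection{Differentials and deformations}
Write $X=\Pi\backslash\D$, where $\D$ is the unit disc and $\Pi$ is a torsion-free cocompact Fuchsian group. We identify a differential on $X$ with its coefficient in the coordinate $z$ of $\D$, and $d^2z$ is Lebesgue measure. On holomorphic $1$-forms $\omega$, and on the space $Q$ of holomorphic quadratic differentials $\varphi$, we use the norms
$$\|\omega\|^2=\frac1\pi\int_X|\omega|^2d^2z, \qquad \|\varphi\|^2=\frac3\pi\int_X|\varphi|^2(1-|z|^2)^2d^2z.$$
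By Gauss--Bonnet, $\int_X(1-|z|^2)^{-2}d^2z=\pi(g-1)$. Hence, by Cauchy--Schwarz, every density $\phi\, d^2z\ge0$ on $X$ satisfies
\begin{equation}\label{CS}
\frac3\pi\int_X\phi^2(1-|z|^2)^2d^2z\ \ge\ \frac{3}{g-1}\Big(\frac1\pi\int_X\phi\, d^2z\Big)^2.
\end{equation}

A smooth Beltrami differential $\nu$ defines surfaces $X_{t\nu}$ for small real $t$. A dot denotes $d/dt$ at $t=0$. The corresponding tangent vector to Teichm\"uller space is the functional $\ell\in Q^*$ given by $\ell(\varphi)=\int_X\varphi\nu\, d^2z$. A non-zero element of $Q$ cannot vanish on an open set, so every $\ell$ is represented by a $\nu$ supported in any prescribed non-empty open set.

We put $F=\log\det\Delta$, a smooth function on Teichm\"uller space.

\subsubsection{Four kernels}
Fix a canonical homology basis. Let $\mathbf v$ be the column of normalised holomorphic $1$-forms and $Y$ the imaginary part of the period matrix $\Omega$. Let $W(z,w)$ be the symmetric bidifferential with vanishing $a$-periods whose only singularity is $(z-w)^{-2}$ on the diagonal. The \emph{Schiffer} and \emph{Bergman kernels} are
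$$S(z,w)=W(z,w)-\pi\,\mathbf v(z)^TY^{-1}\mathbf v(w), \qquad B(z,w)=\pi\,\mathbf v(z)^TY^{-1}\overline{\mathbf v(w)}.$$
They do not depend on the homology basis. Indeed $B(z,w)=\sum\omega_j(z)\overline{\omega_j(w)}$ for any orthonormal basis $\{\omega_j\}$, and $S=-4\pi\partial_z\partial_w\mathcal G$, where $\mathcal G\sim-\frac1{2\pi}\log|z-w|$ is the Green function of $X$ (see \cite{Fay}). The limit
$$s(z)=\lim_{w\to z}\Big(S(z,w)-\frac1{(z-w)^2}\Big)$$
is an element of $Q$ invariant under all automorphisms of $X$.

The two Poincar\'e series are
$$K(z,w)=\sum_{\g\in\Pi}\frac{\g'(w)^2}{(z-\g w)^4}, \qquad L(z,w)=\sum_{\g\in\Pi}\frac{\overline{\g'(w)}^{\,2}}{(1-z\,\overline{\g w})^4}.$$
They converge absolutely away from the poles because $\sum|\g'(w)|^2$ does. The kernel $K$ is symmetric. The kernel $L$ is the reproducing kernel of $Q$, so $L(z,w)=\sum\varphi_j(z)\overline{\varphi_j(w)}$ for any orthonormal basis $\{\varphi_j\}$.

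\subsubsection{Variational formulas}
Off the support of $\nu$, the coordinate $z$ remains holomorphic on $X_{t\nu}$. For $z,w$ off this support, Rauch's formulas (see \cite{Fay}) read
\begin{gather}
\dot\Omega=-2i\int_X\nu\,\mathbf v\mathbf v^Td^2u, \qquad \dot{\mathbf v}(z)=-\frac1\pi\int_X\nu(u)W(z,u)\mathbf v(u)\,d^2u,\label{rauch1}\\
\dot W(z,w)=-\frac1\pi\int_X\nu(u)W(z,u)W(u,w)\,d^2u.\label{rauch2}
\end{gather}

Let $f_t$ be the normalised quasiconformal self-map of $\D$ with Beltrami coefficient $t\nu$. It conjugates $\Pi$ to a Fuchsian group uniformising $X_{t\nu}$. By \cite{Ah}, up to a quadratic polynomial,
$$\dot f(z)=-\frac1\pi\int_\D\Big(\frac{\nu(u)}{u-z}+\frac{z^3\,\overline{\nu(u)}}{1-z\bar u}\Big)d^2u.$$
Off the support of $\nu$ this is a holomorphic Eichler integral of weight $-2$. Three differentiations remove its period polynomials, and folding the integral onto $X$ gives
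\begin{equation}\label{ahl}
\frac16\dot f'''(z)=-\frac1\pi\int_X\Big(K(z,u)\nu(u)+L(z,u)\overline{\nu(u)}\Big)d^2u.
\end{equation}

The first variation of $F$ is also known \cite{ZT, Fay}. Its sign matters to us, so we recall the proof.

\begin{lem}\label{first}
We have $\dot F=\frac2\pi\re\int_Xs\,\nu\,d^2z$.
\end{lem}
\begin{proof}
Both sides depend only on $\ell$, so we may take $\nu$ harmonic. The hyperbolic area form is then unchanged to first order \cite{Ah}. Varying the Dirichlet integral gives
$$\langle\dot\Delta\phi,\phi\rangle=-8\re\int_X\nu\,(\partial_z\phi)^2d^2z$$
for real $\phi$. Let $p_\tau$ and $p^{\D}_\tau$ be the heat kernels of $X$ and $\D$. By rotational invariance, $\partial_z\partial_wp_\tau^{\D}$ vanishes on the diagonal. Therefore
$$\tr(\dot\Delta e^{-\tau\Delta})=-8\re\int_X\nu\;\partial_z\partial_w(p_\tau-p_\tau^{\D})\big|_{w=z}\,d^2z.$$
This decays rapidly both as $\tau\to0$ and as $\tau\to\infty$. The Mellin representation of $\zeta_X$ then gives $\dot F=\int_0^\infty\tr(\dot\Delta e^{-\tau\Delta})d\tau$. Under $\partial_z\partial_w$, integration in $\tau$ replaces the heat kernels by the Green functions. Finally, $-4\pi\partial_z\partial_w$ sends the Green function of $X$ to $S$ and that of $\D$ to $(z-w)^{-2}$.
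\end{proof}

\subsection{The Hessian at a critical point}
By Lemma \ref{first}, $X$ is a critical point of $F$ exactly when $s=0$. Assume this and set
$$M=S^2-K, \qquad N=B^2-L.$$
Near the diagonal, $S-(z-w)^{-2}$ is holomorphic, symmetric and zero for $z=w$, so it is divisible by $(z-w)^2$. Hence $M$ has no pole, and $M\in Q\otimes Q$. Also $N\in Q\otimes\overline Q$. The numbers
$$M[\ell]=\iint M(z,w)\nu(z)\nu(w)\,d^2z\,d^2w, \qquad N[\ell]=\iint N(z,w)\nu(z)\overline{\nu(w)}\,d^2z\,d^2w$$
therefore depend only on $\ell$, and $N[\ell]$ is real.

\begin{thm}\label{hess}
At a critical point of $F$, the real Hessian is the quadratic form
$$H(\ell)=-\frac2{\pi^2}\big(N[\ell]+\re M[\ell]\big).$$
\end{thm}
\begin{proof}
Let $\nu$ and $\nu'$ have disjoint supports. Denote by $S_t$ and $s_t$ the objects attached to $X_{t\nu}$, written in the coordinate $z$ off the support of $\nu$.

Put $V=W-S$ and $\Theta=\int_X\nu\,\mathbf v\mathbf v^Td^2u$. By \eqref{rauch1}, the derivative of $Y^{-1}$ is $Y^{-1}(\Theta+\overline\Theta)Y^{-1}$, and so
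\begin{multline*}
\dot V(z,w)=\frac1\pi\int_X\nu(u)\Big(V(z,u)V(u,w)-W(z,u)V(u,w)-V(z,u)W(u,w)\Big)d^2u\\
+\frac1\pi\int_X\overline{\nu(u)}B(z,u)B(w,u)\,d^2u.
\end{multline*}
Subtracting this from \eqref{rauch2}, we obtain
\begin{equation}\label{Sdot}
\dot S(z,w)=-\frac1\pi\int_X\Big(S(z,u)S(u,w)\nu(u)+B(z,u)B(w,u)\overline{\nu(u)}\Big)d^2u.
\end{equation}
The Fuchsian coordinate of $X_{t\nu}$ is $f_t(z)$. With $\{f_t,z\}$ denoting the Schwarzian derivative, it follows that
$$s_t(z)=\lim_{w\to z}\Big(S_t(z,w)-\frac1{(z-w)^2}\Big)-\frac16\{f_t,z\}.$$
The derivative of $\{f_t,z\}$ at $t=0$ is $\dot f'''$. Thus \eqref{ahl} and \eqref{Sdot} give
$$\dot s(z)=-\frac1\pi\int_X\Big(M(z,u)\nu(u)+N(z,u)\overline{\nu(u)}\Big)d^2u.$$
Lemma \ref{first}, applied to $X_{t\nu}$, shows that the $t'$-derivative of $F(X_{t\nu+t'\nu'})$ at $t'=0$ is $\frac2\pi\re\int_Xs_t\nu'd^2z$. The mixed derivative at $t=t'=0$ is therefore
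$$-\frac2{\pi^2}\re\iint\Big(M(z,u)\nu(u)+N(z,u)\overline{\nu(u)}\Big)\nu'(z)\,d^2u\,d^2z.$$
Since $X$ is critical, this is the Hessian evaluated on the two tangent vectors. Now choose $\nu$ and $\nu'$ so that both represent $\ell$.
\end{proof}

The term $N[\ell]$ is the Hermitian part found in \cite{ZT}. On its own it gives the following restrictions.

\begin{cor}
For $g\ge2$ the determinant has no local minimum. For $g\ge3$ no hyperelliptic surface is a local maximum.
\end{cor}
\begin{proof}
At a critical point, $H(\ell)+H(i\ell)=-4\pi^{-2}N[\ell]$. By \eqref{CS} with $\phi=B(z,z)$, the trace of $N$ is at least $3g^2/(g-1)-(3g-3)>0$. Hence $H$ takes a negative value.

If $X$ is hyperelliptic and $g\ge3$, products of $1$-forms span a subspace of $Q$ of dimension $2g-1<3g-3$. A non-zero $\ell$ annihilating this subspace has $N[\ell]=-\|\ell\|^2<0$, so $H$ takes a positive value.
\end{proof}

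\section{Two local maxima in genus three}

\subsection{Cyclic covers of the line}

\subsubsection{The two curves}\label{curves}
From now on $X$ is the smooth projective model of
$$y^n=x(1-x)^m, \qquad (n,m)=(7,2)\ \text{ or }\ (12,8).$$
Both curves have genus three. The ramification indices of $x$ over $0,1,\infty$ are $(n,n_1,n_\infty)=(7,7,7)$ and $(12,3,4)$ respectively.

The first curve is the Klein quartic \cite{El}. The second is $v^4=u^3+1$, where $u=(1-x)^3/y^4$ and $v=(1-x)^2/y^3$, so that $u^3=(1-x)/x$ and $v^4=1/x$.

Set $G(t)=\Gamma(t)/\Gamma(1-t)$. For $\alpha,\alpha'>0$ with $\alpha+\alpha'<1$ we have the complex beta integral
$$I(\alpha,\alpha'):=\frac1\pi\int_\C|x|^{2\alpha-2}|1-x|^{2\alpha'-2}d^2x=G(\alpha)G(\alpha')G(1-\alpha-\alpha').$$
It is log-convex by H\"older's inequality, and symmetric in $\alpha$, $\alpha'$, $1-\alpha-\alpha'$. Hence
\begin{equation}\label{Imin}
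I(\alpha,\alpha')\ge G(1/3)^3.
\end{equation}

Let $J=\{1,2,4\}$ if $n=7$ and $J=\{1,2,5\}$ if $n=12$. For $j\in J$ let $\langle jm/n\rangle$ be the fractional part of $jm/n$, and put
$$I_j=I(j/n,\langle jm/n\rangle), \qquad \omega_j=(nI_j)^{-1/2}\,x^{j/n-1}(1-x)^{\langle jm/n\rangle-1}dx.$$
The $\omega_j$ are holomorphic of norm $1$. The automorphism $y\mapsto e^{2\pi i/n}y$ multiplies $\omega_j$ by $e^{2\pi ij/n}$, and we say that $\omega_j$ has \emph{character} $j$ modulo $n$. In particular the $\omega_j$ form an orthonormal basis. We define six \emph{monomials}
$$e_{jj}=\omega_j^2, \qquad e_{ij}=\sqrt2\,\omega_i\omega_j\quad(i<j).$$
Their characters are
\begin{equation}\label{chars}
1,2,3,4,5,6 \pmod 7, \qquad\text{respectively}\qquad 2,3,4,6,7,10 \pmod{12}.
\end{equation}
These are distinct, so the monomials form an orthogonal basis of $Q$. None is zero, so $s=0$ and $X$ is a critical point of $F$. Since $B(z,w)^2=\sum_e e(z)\overline{e(w)}$, we have
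\begin{equation}\label{Ndiag}
N[\ell]=\sum_e\big(1-\|e\|^{-2}\big)|\ell(e)|^2.
\end{equation}

\subsubsection{Reduction to one number}
Let $U$ be the span of all the $\omega_j$ if $n=7$, and the span of $\omega_1,\omega_5$ if $n=12$. In each case a group of automorphisms of $X$ preserves $U$ and acts irreducibly on $\operatorname{Sym}^2U\subset Q$.

For $n=7$ this is the irreducible six-dimensional representation of $\mathrm{PSL}_2(\mathbb F_7)$ \cite{El}. For $n=12$, the space $U$ is spanned by $du/v^3$ and $u\,du/v^3$. The four branch points of $u$ are, up to a M\"obius transformation, the vertices of a regular tetrahedron. The tetrahedral group preserves the binary quartic with these roots up to scalars, so its elements lift to $X$. Up to scalars, the lifts act on $\operatorname{Sym}^2U$ as on binary quadratic forms, and this action is irreducible.

Call the monomials in $\operatorname{Sym}^2U$ \emph{inner}. Let $e^*$ be the unique monomial of character $-2$, namely $e_{14}$ if $n=7$ and $e_{55}$ if $n=12$. Write $M=\sum m_{e,e'}\,e\otimes e'$ and set
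$$c=|m_{e_{11},e^*}|.$$

\begin{prop}\label{reduce}
The Hessian $H$ is negative definite provided that $c<5/9$ when $n=7$, and $c<1/2$ when $n=12$.
\end{prop}
\begin{proof}
The kernel $M$ is invariant under automorphisms. So $m_{e,e'}=0$ unless the characters of $e$ and $e'$ add up to $0$. By \eqref{chars}, only inner monomials occur in $M$.

In the basis of inner monomials our group acts irreducibly by unitary matrices $\rho$, and the matrix $\mathbf m=(m_{e,e'})$ satisfies $\rho\,\mathbf m\rho^T=\mathbf m$. Hence $\mathbf m\mathbf m^*$ commutes with every $\rho$ and is scalar. The row of $e_{11}$ has at most one non-zero entry, so the scalar is $c^2$. Therefore
\begin{equation}\label{Mbound}
|M[\ell]|\le c\sum_{e\text{ inner}}|\ell(e)|^2.
\end{equation}

By Schur's lemma, $\|e\|^2$ has the same value $\beta$ for all inner $e$. Let $d=\dim U$ and apply \eqref{CS} to $\phi=\sum_{\omega_j\in U}|\omega_j|^2$, whose square is $\sum_{e\text{ inner}}|e|^2$. This gives $\frac12d(d+1)\beta\ge\frac32d^2$. Thus
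\begin{equation}\label{beta}
1-\beta^{-1}\ge 5/9\quad(n=7), \qquad 1-\beta^{-1}\ge 1/2\quad(n=12).
\end{equation}

For $n=12$ there remain $e_{22}$, $e_{12}$ and $e_{25}$. By \eqref{CS}, $\|e_{22}\|^2\ge3/2$. For $i<j$, the integral $\frac1\pi\int_X|\omega_i\omega_j|\,d^2z$ is a value of $I$ divided by $\sqrt{I_iI_j}$. So \eqref{CS} and \eqref{Imin} give
$$\|e_{ij}\|^2\ge\frac{3\,G(1/3)^6}{I_iI_j}.$$
The values \eqref{Gvalues} below show that $3G(1/3)^6>179$, while $I_1<16.3$, $I_2<9.8$ and $I_5<8.2$. Hence $\|e\|>1$ for these three monomials.

Together with \eqref{Ndiag}, \eqref{Mbound} and \eqref{beta}, this shows that $N[\ell]>|M[\ell]|$ for $\ell\ne0$. The proposition now follows from Th.~\ref{hess}.
\end{proof}

\subsection{Expansions at the totally ramified point}

\subsubsection{The Schiffer kernel}
The function $x$ on $\D$ is the quotient map of a triangle group of signature $(n,n_1,n_\infty)$. We choose the coordinate $z$ so that the upper half of the $x$-plane corresponds to a triangle whose vertex over $x=0$ is $z=0$ and whose vertex over $x=1$ is a point $\xi\in(0,1)$. Put
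$$a=\frac12\Big(1-\frac1n-\frac1{n_1}-\frac1{n_\infty}\Big), \qquad b=a+\frac1{n_\infty},$$
so that $(a,b)=(\frac27,\frac37)$, respectively $(\frac16,\frac5{12})$. The Schwarz triangle map is
\begin{equation}\label{schwarz}
z=Cx^{1/n}\,\frac{{}_2F_1(a+\frac1n,b+\frac1n;1+\frac1n;x)}{{}_2F_1(a,b;1-\frac1n;x)}=Cx^{1/n}\big(1+\lambda x+O(x^2)\big),
\end{equation}
with $C>0$. The linear terms of the two series give $\lambda=\frac1{14}$, respectively $\lambda=\frac{17}{429}$.

The hyperbolic law of cosines gives
$$\xi^2=\frac{\sin\pi a\,\sin\pi b}{\sin\pi(a+\frac1n)\,\sin\pi(b+\frac1n)}.$$
Setting $x=1$ in \eqref{schwarz} and using Gauss's summation formula and the reflection formula, we obtain
\begin{equation}\label{C}
C^2=\frac{n^2}{G(1/n)^2}\cdot\frac{G(a+\frac1n)\,G(b+\frac1n)}{G(a)\,G(b)}.
\end{equation}

\begin{lem}\label{Scoef}
We have $S(0,z)=z^{-2}+A\,C^{-n}z^{n-2}+O(z^{2n-2})$, where $A=-1/7$ if $n=7$ and $A=3/13$ if $n=12$.
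\end{lem}
\begin{proof}
The differential $S(0,z)\,dz$ has a double pole at the point over $x=0$ and no other pole. By the invariance of $S$, it has character $-1$. The differential $\eta=dx/(xy)$ has the same properties. There is no non-zero holomorphic form of character $-1$, so the two are proportional. By \eqref{schwarz}, a primitive of $\eta$ is
$$-nx^{-1/n}\Big(1-\frac{m}{n(n-1)}x+\cdots\Big)=-\frac{nC}z\Big(1+\Big(\lambda-\frac m{n(n-1)}\Big)\frac{z^n}{C^n}+\cdots\Big).$$
Differentiating and dividing by $nC$ gives the expansion, with $A=m/n-(n-1)\lambda$.
\end{proof}

\subsubsection{The Poincar\'e series}
By the symmetry of $K$, the coefficient of $z^{n-4}$ in $K(0,z)$ is $P\,C^{-n}$, where
\begin{equation}\label{Pdef}
P=\binom{n-1}3C^n\sum_{1\ne\g\in\Pi}\frac{\g'(0)^2}{(\g0)^n}.
\end{equation}

Our triangle is acute. Let $h$ be the length of its altitude from $0$, and let $\theta\in(0,\pi/n)$ be the angle between this altitude and $[0,\xi]$. Put $k=\cosh h$ and $r=\tanh h$. The two right triangles cut out by the altitude give
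\begin{equation}\label{k}
\sin\theta=\frac{\cos\frac\pi{n_1}}k, \qquad k^2\sin^2\frac\pi n=\cos^2\frac\pi{n_1}+\cos^2\frac\pi{n_\infty}+2\cos\frac\pi n\cos\frac\pi{n_1}\cos\frac\pi{n_\infty}.
\end{equation}
We set
\begin{equation}\label{ET}
\psi=(n-4)\theta-\frac{4\pi m}n, \qquad E=2\binom{n-1}3\frac{C^n}{k^4r^n}, \qquad T=\frac{(2k-1)^2}{k-1}-n.
\end{equation}

\begin{prop}\label{Kcoef}
We have $|P-nE\cos\psi|\le ET$.
\end{prop}
\begin{proof}
Let $\sigma_0$ and $\sigma_1$ be the counterclockwise rotations about $0$ and $\xi$ through $2\pi/n$ and $2\pi/n_1$. They generate the triangle group, and $\Pi$ is the normal subgroup fixing the function $y$. The orders of vanishing of $y$ at $0$ and $\xi$ are $1$ and $n_1m/n$. Hence
$$y\circ\sigma_0=e^{2\pi i/n}y, \qquad y\circ\sigma_1=e^{2\pi im/n}y.$$
It follows that $\g_+=\sigma_1\sigma_0^{-m}$ and $\g_-=\sigma_1^{-1}\sigma_0^m$ lie in $\Pi$. It also follows that the $2n$ triangles with a vertex at $0$ form a fundamental domain for $\Pi$.

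We first compute the terms of \eqref{Pdef} given by the elements $\sigma_0^j\g_\pm\sigma_0^{-j}$, $0\le j<n$. The rotation $\sigma_1$ is the product of two reflections, and $\sigma_10$ is the mirror image of $0$ in the side of the fundamental domain that leaves $\xi$ downwards. So $\sigma_10=re^{-i\theta}$. With $\varepsilon=e^{2\pi i/n_1}$ we also have
$$\sigma_10=\frac{\xi(1-\varepsilon)}{1-\varepsilon\xi^2}, \qquad \sigma_1'(0)=\frac{\varepsilon(1-\xi^2)^2}{(1-\varepsilon\xi^2)^2},$$
so $\sigma_1'(0)/(\sigma_10)^2$ is real. Since $|\sigma_1'(0)|=1-r^2=k^{-2}$, we get $\sigma_1'(0)^2=k^{-4}e^{-4i\theta}$, and therefore
$$\frac{\g_+'(0)^2}{(\g_+0)^n}=\frac{e^{i\psi}}{k^4r^n}.$$
The term of $\g_-$ is the complex conjugate, and conjugation by $\sigma_0$ leaves a term unchanged. The $2n$ elements are distinct because $0<\theta<\pi/n$. Together they contribute $nE\cos\psi$ to $P$.

For the other terms, put $R=\tanh(h/2)$. The disc $|z|<R$ lies in the fundamental domain, so its translates under $\Pi$ are disjoint. In particular $r_\g:=|\g0|\ge r$ for $\g\ne1$. The translate by $\g$ has Euclidean radius $R(1-r_\g^2)/(1-r_\g^2R^2)$, and a comparison of Euclidean areas gives
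$$\sum_{\g\ne1}\frac{(1-r_\g^2)^2}{(1-r_\g^2R^2)^2}\le R^{-2}-1=\frac2{k-1}.$$
The function $t\mapsto(1-t^2R^2)^2t^{-n}$ decreases on $(0,1)$, and $1-r^2R^2=(2k-1)/k^2$. As $|\g'(0)|=1-r_\g^2$, we deduce that
$$\sum_{\g\ne1}\Big|\frac{\g'(0)^2}{(\g0)^n}\Big|\le\frac{2(2k-1)^2}{(k-1)\,k^4r^n}.$$
The $2n$ terms already computed account for $2n/(k^4r^n)$ of the left-hand side. So the remaining terms contribute at most $ET$ to $|P|$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
The Klein quartic and the curve $v^4=u^3+1$ are critical points of $\log\det\Delta$ on the Teichm\"uller space of genus three, with negative definite Hessian. In particular, both are strict local maxima of the determinant of the Laplacian on $\mathcal M_3$.
\end{thm}
\begin{proof}
We saw in Sect.~\ref{curves} that both curves are critical points. It remains to verify the hypothesis of Prop.~\ref{reduce}.

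By \eqref{schwarz}, $\omega_j(z)=(n/I_j)^{1/2}C^{-j}z^{j-1}+\cdots$. The only monomial that does not vanish at $0$ is $e_{11}$, so
$$M(0,z)=m_{e_{11},e^*}\,e_{11}(0)\,e^*(z).$$
The coefficient of $z^{n-4}$ in this expression has absolute value $c\,D\,C^{-n}$, where
\begin{equation}\label{Ddef}
D=\frac{49\sqrt2}{I_1^2}\quad(n=7), \qquad D=\frac{144}{I_1I_5}\quad(n=12).
\end{equation}
Here we used that $I_1=I_4$ when $n=7$. On the other hand $M=S^2-K$, so by Lemma \ref{Scoef} and \eqref{Pdef} the same coefficient is $(2A-P)C^{-n}$. Prop.~\ref{Kcoef} now gives
\begin{equation}\label{final}
c\le\frac{|2A-nE\cos\psi|+ET}{D}.
\end{equation}

To evaluate the right-hand side we use $G(1-t)=1/G(t)$ and the following values, rounded to the digits shown:
\begin{equation}\label{Gvalues}
\begin{aligned}
G(\tfrac17)&=5.92174, & G(\tfrac27)&=2.46797, & G(\tfrac37)&=1.32653, & G(\tfrac13)&=1.97836,\\
G(\tfrac1{12})&=10.8943, & G(\tfrac16)&=4.93124, & G(\tfrac14)&=2.95868, & G(\tfrac5{12})&=1.39173.
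\end{aligned}
\end{equation}
Formulas \eqref{C}, \eqref{k}, \eqref{ET} and \eqref{Ddef} then give:
$$
\begin{array}{c|c|c}
 & n=7 & n=12\\ \hline
2A & -2/7 & 6/13\\
C^2 & 0.42681 & 0.52306\\
k & 4.04892 & 4.62518\\
\cos\psi & -0.97493 & 0.33624\\
E & 0.009423 & 0.019681\\
T & 9.524 & 6.777\\
nE\cos\psi & -0.0643 & 0.0794\\
ET & 0.0897 & 0.1334\\
D & 0.5709 & 1.0850
\end{array}
$$
For $n=7$ the numerator of \eqref{final} is less than $0.312$ and $D>0.570$, so
$$c<0.548<5/9.$$
For $n=12$ the numerator is less than $0.517$ and $D>1.084$, so
$$c<0.477<1/2.$$
By Prop.~\ref{reduce}, the Hessian is negative definite in both cases. The last assertion follows because $\mathcal M_3$ is locally the quotient of Teichm\"uller space by a finite group.
\end{proof}

\begin{cor}\label{two}
The determinant of the Laplacian has at least two strict local maxima on $\mathcal M_3$. Equivalently, the height has at least two strict local minima.
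\end{cor}
\begin{proof}
The second curve has an automorphism of order $12$. The automorphism group $\mathrm{PSL}_2(\mathbb F_7)$ of the Klein quartic has no element of that order, so the two curves are different points of $\mathcal M_3$.
\end{proof}

\end{document}
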